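# Solving SDD Systems in Linear Work and Polylogarithmic Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that solves an $n\times n$ symmetric diagonally dominant (SDD) system with $m$ nonzero entries to relative error $\varepsilon$ in $O(m\log(1/\varepsilon))$ work and $\log^{O(1)}n\cdot\log(1/\varepsilon)$ depth. For constant accuracy the work is linear in the input size. This was not previously known even sequentially, where the best bound was $m(\log\log n)^{O(1)}\log(1/\varepsilon)$.

## 1. Introduction

Spielman and Teng showed that SDD systems can be solved in nearly linear time. Blelloch, Gupta, Koutis, Miller, Peng and Tangwongsan showed that nearly linear work is compatible with nontrivial parallelism. Later work has reduced both costs. The table omits the factor $\log(1/\varepsilon)$.

| Reference | Work | Depth |
|---|---|---|
| Spielman–Teng [ST04] | $m\log^{O(1)}n$ | sequential |
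| Koutis–Miller–Peng [KMP11] | $m\log n\,(\log\log n)^{O(1)}$ | sequential |
| Cohen et al. [C+14] | $m\sqrt{\log n}\,(\log\log n)^{O(1)}$ | sequential |
| Jambulapati–Sidford [JS21] | $m(\log\log n)^{O(1)}$ | sequential |
| Blelloch et al. [B+11] | $m\log^{O(1)}n$ | $m^{1/3+c}$, any fixed $c>0$ |
| Peng–Spielman [PS14], Kyng et al. [K+16] | nearly linear | polylogarithmic |
| Sachdeva–Zhao [SZ23] | $O(\min(m\log^3n,\ m\log n+n\log^6n)\log\log n)$ | $O(\log^2n\log\log n)$ |
| **This paper** | $O(m)$ | $\log^{O(1)}n$ |

Linear time was known in special cases, such as planar graphs [KM07] and graphs of sufficiently large polylogarithmic average degree [KLP12].

Write $\|x\|_A=\sqrt{x^\top Ax}$, and let $A^+$ be the pseudoinverse of $A$.

**Theorem 1.** There is a randomized algorithm that, given an $n\times n$ SDD matrix $A$ with $m\ge n$ nonzero entries, a vector $g$, and $0<\varepsilon\le1/2$, returns $x$ with
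$$\mathbb E\,\|x-A^+g\|_A^2\le\varepsilon^2\|A^+g\|_A^2 .$$
It uses $O(m\log(1/\varepsilon))$ work and $\log^{O(1)}n\cdot\log(1/\varepsilon)$ depth in the worst case. These bounds do not depend on the range of the entries or on the condition number.

This is the same type of error guarantee as in [JS21]. By Markov's inequality, $O(m\log(1/(\varepsilon\delta)))$ work gives relative error $\varepsilon$ with probability $1-\delta$. The work is optimal for constant $\varepsilon$. We count exact arithmetic operations, and the hidden constants are very large.

The proof has two main ingredients.

**Boosted forests.** Some graphs force average stretch $\Omega(\log n)$ on every spanning tree [AKPW95]; a recent preprint gives the matching upper bound [Haj26]. We avoid this lower bound by letting a random tree increase the weights of its edges, provided that each edge's *expected* weight increases only by a constant factor.

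Let $G$ have weights $w_e>0$ and resistances $r_e=1/w_e$. A *boosted forest* is a function $b:E\to\mathbb Z_{\ge0}$ with acyclic support. An edge $f$ in the support gets resistance $r_f/b_f$. For $e=uv$, let $\operatorname{str}_b(e)$ be the resistance of the $u$–$v$ path in this forest divided by $r_e$, or $\infty$ if there is no such path.

**Theorem 2.** Let $z$ be any sufficiently large power of two. Given a weighted multigraph with $m$ edges, one can compute a random boosted forest $b$ and an edge set $E'$ such that:

1. $\mathbb E\,b_e\le2$ for every edge $e$;
2. $\mathbb E|E'|\le4m/z^9$;
3. $\operatorname{str}_b(e)\le2z^{16}$ for every $e\notin E'$;
4. $\mathbb E[\operatorname{str}_b(e)\mathbf 1_{e\notin E'}]\le2z^7$ for every edge $e$.

The expected work is $z^{O(1)}m$ and the expected depth is $(z\log m)^{O(1)}$.

**A recursion that samples only matrix–vector products.** Sampling a graph without logarithmic oversampling need not give a constant-factor spectral approximation. An error that is small in the sample's norm can then be large in the original norm, so solving the sampled system to constant accuracy is not enough. We instead fix a chain of reweightings of the *whole* graph and measure all errors in their norms. Each matrix–vector product uses a fresh sample. A recursive call is still cheap, because its samples can be drawn in advance and the spanning tree compressed to their endpoints.

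Sections 3 and 4 prove Theorem 2. Section 5 builds the chain, and Sections 6 and 7 give the solver.

## 2. Model and tools

We use a randomized CRCW PRAM. Real addition, subtraction, multiplication, division, square roots and comparisons have unit cost. So do biased coin flips, uniform random indices, extracting a binary exponent $\lfloor\log_2x\rfloor$, and forming $2^k$. Exponents are treated as ordinary integers.

Graphs may have parallel edges. Isolated vertices are ignored. The following primitives take linear expected work and polylogarithmic expected depth [JaJ92, RR89, HZ01]:

- prefix sums, and sorting integers from a range of linear size;
- spanning forests;
- preorder numbers, subtree sums, root-path sums and batches of lowest common ancestor (LCA) queries in a forest.

In particular, tree Laplacian systems can be solved exactly within these bounds. We use two further results.

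**Fact A** ([SZ23, Theorem 1.1]). A Laplacian system with $N$ edges can be solved to relative error $1/100$ in its own norm, with probability at least $1/2$, in $O(N\log^4N)$ work and polylogarithmic depth.

The quantity $x^\top Lx-2g^\top x$ differs from $\|x-L^+g\|_L^2$ by a constant when $g$ is in the range of $L$. Keeping the best of $k$ runs therefore reduces the failure probability to $2^{-k}$.

**Fact B** (matrix Chernoff [Tro12]). Let $Z$ be a sum of independent $n\times n$ positive semidefinite matrices, each of norm at most $\rho$, with $\mathbb EZ=I$. Then $\Pr[\|Z-I\|>1/10]\le2ne^{-1/(300\rho)}$.

We also need a standard way of subdividing trees. Orient each tree away from an arbitrary top vertex.

**Lemma 3.** Let the vertices of a forest $F$ have positive integer masses of total $\mu$. Given a vertex set $W_0$ and an integer $s\ge1$, the primitives above compute an LCA-closed set $W\supseteq W_0$ with $|W|\le2(|W_0|+\mu/s)$. Each component of $F-W$ has mass less than $2s$ and is joined to $W$ by at most two edges.

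*Proof.* List the vertices in preorder, repeating each according to its mass. Add every $s$-th entry to $W_0$. Then add the LCA of each two consecutive selected vertices in the same tree. This gives the LCA closure and at most doubles the size.

A component of $F-W$ has at most one neighbor above it and, by closure, at most one below it. It therefore occupies at most two intervals of the list, and neither contains a selected entry. ∎

A *segment* is a path of $F$ with both ends in $W$ and no interior vertex in $W$. For LCA-closed $W$, distinct segments share no edges or interior vertices. *Compressing* a tree to $W$ replaces each segment by one edge of the same total resistance and deletes everything else. The result is a tree on $W$.

## 3. Forests with few roots

Throughout this section $z$ is a sufficiently large power of two and
$$M=z^{180}.$$
Constants in $O(\cdot)$ do not depend on $z$. Both algorithms below take $z^{O(1)}m$ expected work and $(z\log m)^{O(1)}$ expected depth.

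A *rooted forest* $(F,R)$ of $G$ is a forest $F$ on $V(G)$, made of edges of $G$, together with a set $R$ of roots, at most one per tree. We assign routes to edges $e=uv$ as follows.

- If $u,v$ lie in one tree, $e$ is *internal*. Its route $P_e$ is the tree path between them.
- If $u,v$ lie in different trees that both have roots, $e$ is *external*. Its route $P_e$ is the union of the paths from $u$ and $v$ to their roots.
- Other edges have no route.

Such forests underlie Madry's $j$-trees [Mad10].

### 3.1 Short routes

**Lemma 4.** Given edge lengths $\ell_e>0$, one can compute a random rooted forest with the following properties, where $s_e=\ell(P_e)/\ell_e$, and $s_e=\infty$ if $e$ has no route.

1. $\mathbb E|R|=O(m/M)$.
2. Each route has at most $2M$ edges, and each edge lies on at most $M$ routes.
3. $\mathbb E\min(s_e,z^{12})\le z^3$ for every $e$.

The proof combines the scheme of [AKPW95], random-shift clustering [MPX13] with capped geometric shifts (cf. [FGV21]), and the gaps between weight classes used in [B+11]. An unusually large shift will create a root.

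*Proof.* **Step 1: separate the scales.** Choose $o$ uniformly from $\{0,\dots,M-1\}$. Define integers $c(e),h(e),i(e)$ by
$$z^{c(e)-1}\le\ell_e<z^{c(e)},\qquad c(e)+o=Mh(e)+i(e),\qquad0\le i(e)<M .$$
Call $h(e)$ the *block* of $e$. Set aside the edges with $i(e)<180$; this happens to each edge with probability $180/M$. The forest will use only the other edges, which we call retained.

Put $U_h=z^{Mh-o}$. A retained edge $e$ of block $h$ satisfies
$$\ell_e\le U_hz^{i(e)}\le z\ell_e,\qquad\text{and}\qquad \ell_e\ge M\ell_f\ \text{ for every } f \text{ in a lower block}. \tag{1}$$

Let $E_{<h}$ be the retained edges in blocks below $h$. The *volume* of a vertex set is the sum of its degrees in $G$. A set is *small* if its volume is at most $M$, and *large* otherwise.

Form an auxiliary graph $\Gamma$ with one edge of length $z^{i(e)}$ for each retained edge $e$. An endpoint $u$ of a block-$h$ edge becomes the node $(h,C)$ if the component $C$ of $u$ in $(V,E_{<h})$ is small. Otherwise it becomes a special node $\infty$. Different blocks share only the node $\infty$.

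A search from $u$, stopped once its volume exceeds $M$, finds this node in $M^{O(1)}$ time. We name $(h,C)$ by the lowest-numbered block-$h$ edge end in $C$.

**Step 2: cluster $\Gamma$.** We maintain a partition of $\Gamma$ into trees, called clusters, which are initially singletons. We also maintain a node set $R_\Gamma$, initially $\{\infty\}$. There are stages $i=0,\dots,M+10$. An edge $e$ is *active* in stages $i(e),\dots,i(e)+11$, unless it has already been *settled*. Put
$$\rho=z/16,\qquad q=(\log_2M)/\rho .$$

In each stage, first settle the active edges whose ends lie in one cluster. Then consider the unweighted graph formed by the remaining active edges on the clusters they touch.

Each cluster $x$ in this graph independently draws an integer $\delta_x\ge0$ with $\Pr[\delta_x\ge k]=(1-q)^k$. If $\delta_x\ge\rho$, we *mark* $x$, add one of its nodes to $R_\Gamma$, and set $\bar\delta_x=2\rho+1$. Otherwise $\bar\delta_x=\delta_x$.

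Each cluster $u$ joins the center $x$ that maximizes the score $\bar\delta_x-\operatorname{dist}(x,u)$, with ties broken by a fixed order. Every cluster on a shortest $x$–$u$ path then also joins $x$. We can therefore merge the clusters joining $x$ along a breadth-first tree of depth at most $2\rho+1$. This takes $O(\rho)$ rounds of edge relaxations. An active edge is settled if its ends have the same center, or if both have marked centers.

Clusters have diameter at most $z^i$ before stage $i$. This follows by induction, because a merged cluster has diameter at most $(8\rho+5)z^i\le z^{i+1}$. Over all stages at most $24m$ shifts are drawn, and each causes a mark with probability $(1-q)^\rho\le1/M$.

*Claim. Given the earlier stages, an active edge remains unsettled with probability at most $8q$.*

Let the edge join clusters $u\ne v$, and let $B$ be the set of clusters within distance $\rho$ of $u$. Winning scores are nonnegative, so any unmarked center of $u$ or $v$ lies in $B$. Condition on the shifts outside $B$, and let $y^*$ be the best score they offer to $u$ (possibly $-\infty$).

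For $x\in B$ put $y_x=\delta_x-\operatorname{dist}(x,u)$, and let $Y=\max_{x\in B}y_x$. For every integer $t$,
$$\Pr[y_x\ge t+1]\ge(1-q)\Pr[y_x\ge t].$$
Condition on the other values, apply this three times, and sum over $x$. It follows that, with probability at least $(1-q)^3$, one $y_x$ exceeds all the others by at least $3$. Next, conditioning on the first $x$ with $y_x\ge t$ shows that $\Pr[Y=t]\le q$. Hence $|Y-y^*|\ge3$ with probability at least $1-5q$.

Suppose both events hold. If $B$ contains a marked cluster, it offers both $u$ and $v$ a score of at least $\rho$, so both have marked centers. Otherwise the $y_x$ are the true scores at $u$, and every score changes by at most one from $u$ to $v$. If $Y>y^*$, both ends have the same center. If $Y<y^*$, both have centers outside $B$, and these are marked. This proves the claim.

After the last stage, extend the clusters to a maximal spanning forest $F_\Gamma$ of $\Gamma$. If an edge was settled in stage $i$, its ends are at distance at most $2z^{i+1}$ in $F_\Gamma$ once the nodes of $R_\Gamma$ are identified.

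**Step 3: return to $G$.** Let $F_0$ be the edges of $G$ corresponding to $F_\Gamma$. For each $h$:

- $F_0\cap E_{<h}$ is acyclic;
- it connects each small component of $(V,E_{<h})$;
- each of its trees inside a large component is itself large.

We prove this by induction on $h$. The block-$h$ edges of $F_\Gamma$ form a maximal spanning forest of block $h$ after the small components are contracted and all large components are identified. Adding these edges therefore creates no cycle. A new component containing no old large component becomes connected. In any other new component, every vertex becomes connected to an old large tree.

For each $(h,C)\in R_\Gamma$, choose a vertex of $C$. Apply Lemma 3 to $F_0$ and these vertices, with degrees as masses and $s=M/2$. Call the resulting set $R$. Then $\mathbb E|R|=O(m/M)$, and the components of $F_0-R$ have volume less than $M$. Consequently every vertex in a large component of $(V,E_{<h})$ reaches $R$ by at most $M$ edges of $F_0\cap E_{<h}$.

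For $e=uv$, define
$$d^*_e=\min\{d_{F_0}(u,v),\ d_{F_0}(u,R)+d_{F_0}(v,R)\}.$$
Suppose $e$ lies in block $h$ and was settled in stage $i(e)+k$. The distance in Step 2 is realized by one path avoiding $R_\Gamma$, or by two paths that stop on first reaching $R_\Gamma$. These paths use only block-$h$ edges.

Lifting them to $F_0$ adds at most $M$ lower-block edges per visited node. By (1), those edges together are no longer than any retained block-$h$ edge. Hence
$$d_e^*\le2U_h\cdot2z^{i(e)+k+1}+2\ell_e\le5z^{k+2}\ell_e. \tag{2}$$

**Step 4: separate the roots.** From each segment of $(F_0,R)$, delete one edge chosen with probability proportional to its length, as in Karp's embedding of a cycle [Kar89]. This gives a rooted forest $(F,R)$.

Every route has at most $2M$ edges, by the volume bound. Each edge of $F$ touches exactly one component of $F_0-R$, and lies only on routes of edges with an endpoint in that component. This proves property 2.

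We claim that $\mathbb E\,\ell(P_e)\le2d_e^*$ over the deletions. Consider a vertex attached at position $x$ to a segment of length $S$. Its expected travel along the segment to its new root is $2x(S-x)/S\le2\min(x,S-x)$. So each vertex's expected distance to its root is at most twice its old distance to $R$. This handles the case where the second term attains $d_e^*$.

In the other case, the $u$–$v$ path avoids $R$ and overlaps at most one segment. If the overlap has length $y$, the path is cut with probability $y/S$, and the route then grows by at most $S$. This proves the claim.

Finally, combining (2) with Step 2 gives
$$\mathbb E\min(s_e,z^{12})\le z^{12}\Big(\frac{180}M+(8q)^{12}\Big)+\sum_{k=0}^{11}10z^{k+2}(8q)^k=O(z^2\log^{12}z)\le z^3 .\qquad∎$$

### 3.2 Spreading the load

We will boost the routes of some external edges. The next lemma ensures that no single edge pays too much for this in expectation.

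**Lemma 5.** Given resistances $r_e$, one can compute a random rooted forest and a set $E_{\rm rej}$ of rejected edges such that every other edge has a route. Let $C$ be the set of external edges that are not rejected. One also obtains numbers $\alpha_{e,f}>0$ for $e\in C$ and $f\in P_e\cup\{e\}$, taken to be zero for all other pairs, such that:

1. $\mathbb E|R|=O(m/M)$ and $\mathbb E|E_{\rm rej}|\le2m/z^9$;
2. $r(P_e)\le z^{16}r_e$ for $e\notin E_{\rm rej}$, and $\mathbb E[r(P_e)\mathbf 1_{e\notin E_{\rm rej}}]\le z^7r_e$ for every $e$;
3. $\sum_{f\in P_e\cup\{e\}}r_f/\alpha_{e,f}\le r_e$ for $e\in C$;
4. $\mathbb E\sum_{e\in C}\alpha_{e,f}\le8z^{145}$ for every $f$.

*Proof.* A *round* applies Lemma 4 with lengths $\ell_e=r_e^{3/4}$ and rejects the edges with $s_e>z^{12}$. Each edge is rejected with probability at most $z^{-9}$. For any other edge,
$$r(P_e)/r_e\le s_e^{4/3}\le z^4\min(s_e,z^{12}),$$
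which gives property 2. For $e\in C$, Hölder's inequality gives
$$\sum_{f\in P_e\cup\{e\}}\sqrt{r_f/r_e}\le1+(2M)^{1/3}s_e^{2/3}\le\Lambda:=2z^{68}.$$
Set $\alpha_{e,f}=\Lambda\sqrt{r_f/r_e}$. Then property 3 holds, and $\sum_f\alpha_{e,f}\le\Lambda^2$.

Call $\sum_e\alpha_{e,f}$ the *load* of $f$. In one round the total load is at most $m\Lambda^2$, and each edge has load at most $M\Lambda^2$.

Run $M$ rounds. Once an edge's accumulated load exceeds $M\Lambda^2z^9$, remove it from the graph and count it as rejected in all later rounds. At most $m/z^9$ edges are removed, and no edge accumulates more than $2M\Lambda^2z^9$. Output a uniformly random round. Each edge then has expected load at most $2\Lambda^2z^9=8z^{145}$. ∎

## 4. Proof of Theorem 2

Move the endpoints of each edge of $C$ to their roots, keeping its resistance. This gives the *core*, a multigraph on $R$. We recurse on a sparse random sample of the core, as in the minimum spanning tree algorithm of [KKT95]. Since any given edge is rarely sampled, we can afford to boost the resulting forest by a large factor.

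We must show that a forest that is good for the sample is good for most of the core. We use a sample-compression argument in the style of [LW86].

**Lemma 6.** Fix a multigraph with $\nu$ vertices and edge set $C$, and numbers $\sigma\ge1$ and $0<p,\lambda,\tau\le1$. For a boosted forest $b$ let $B(b)=\{e\in C:\operatorname{str}_b(e)>\sigma\}$. Let $S$ contain each edge independently with probability $p$.

Let $b'$ be a random boosted forest supported on $S$, depending on $S$ arbitrarily, with $\mathbb E\sum_eb'_e\le2p|C|$. Then
$$\mathbb E|B(b')|\le(1+\lambda)\left(\frac{\mathbb E|B(b')\cap S|}p+\frac{2\nu\ln(1/\tau)}{p\lambda}+\frac{3\tau|C|}\lambda\right).$$

*Proof.* Put $\psi(b)=\prod_{e\in\operatorname{supp}b}\tau^2e^{-\tau b_e}$, and sum over all boosted forests:
$$Z=\sum_b\psi(b)\,\mathbf 1_{\operatorname{supp}b\subseteq S}\,\exp\!\Big(p(1-e^{-\lambda})|B(b)|-\lambda|B(b)\cap S|\Big).$$
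For fixed $b$, the sets $B(b)$ and $\operatorname{supp}b$ are disjoint. The exponential is therefore independent of the indicator, and its expectation is at most one. Thus
$$\mathbb EZ\le\Big(1+p\tau^2\sum_{k\ge1}e^{-\tau k}\Big)^{|C|}\le e^{p\tau|C|}.$$
The term indexed by $b'$ is at most $Z$, and $|\operatorname{supp}b'|\le\nu$. Taking logarithms and applying Jensen's inequality gives
$$p(1-e^{-\lambda})\,\mathbb E|B(b')|\le\lambda\,\mathbb E|B(b')\cap S|+2\nu\ln(1/\tau)+3p\tau|C| .$$
Now use $1-e^{-\lambda}\ge\lambda/(1+\lambda)$. ∎

**The algorithm.** Let $z_0$ be the parameter in Theorem 2, and put $z_j=z_02^{\lceil\log_2(j+1)\rceil}$. Then $z_0(j+1)\le z_j<2z_0(j+1)$ and $z_{j+1}\le2z_j$. At recursion depth $j$ we use
$$z=z_j,\qquad M=z^{180},\qquad p=z^{-168},\qquad\sigma=z^{17}.$$

If the graph has at most $z$ edges, return a minimum-resistance spanning forest with all boosts equal to one, and $E'=\emptyset$. All stretches are then at most $z$. Otherwise:

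1. Apply Lemma 5 and form the core.
2. Sample each core edge with probability $p$. Recurse on the sample $S$ at depth $j+1$, obtaining $b'$.
3. For $f\in F\cup\operatorname{supp}b'$, let $b_f$ be the least power of two that is at least $\max\{1,\ \sigma\sum_{e\in C}\alpha_{e,f}b'_e\}$. Set $b_f=0$ elsewhere.
4. Return $b$ and $E'=E_{\rm rej}\cup B(b')$, where $B(b')$ is evaluated in the core using LCA queries.

The support of $b$ is acyclic, because $b'$ is a forest on the roots. Define
$$\eta_j=\sum_{i\ge j}3z_i^{-9}\prod_{k=j}^i(1+z_k^{-2}),$$
so that $\eta_j=(1+z_j^{-2})(3z_j^{-9}+\eta_{j+1})$ and $\eta_0\le4z_0^{-9}$.

We prove that a depth-$j$ call on $m$ edges satisfies properties 1, 3 and 4 with $z=z_j$, and that $\mathbb E|E'|\le\eta_jm$. Edge counts never increase and $z_j\to\infty$, so we may use backward induction on $j$.

**Boosts.** Given the output of Lemma 5, induction gives $\mathbb Eb'_e\le2p$ for each core edge. Hence
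$$\mathbb Eb_f\le1+2\sigma\cdot2p\cdot8z^{145}=1+32z^{-6}\le2 .$$

**Stretch.** Let $e\in\operatorname{supp}b'$. By Lemma 5(3), the path $P_e\cup\{e\}$ between its two roots has boosted resistance at most $r_e/(\sigma b'_e)$. Distances between roots under $b$ are therefore at most $1/\sigma$ times their distances under $b'$.

It follows that every $e\notin E'$, whether internal or external, satisfies
$$\operatorname{str}_b(e)\le r(P_e)/r_e+1 .$$
Properties 3 and 4 now follow from Lemma 5(2).

**Exceptional edges.** Since $2z_{j+1}^{16}\le\sigma$, the set $B(b')\cap S$ lies in the exceptional set of the recursive call. Given the core, its expected size is at most $\eta_{j+1}p|C|$.

Apply Lemma 6 with $\lambda=z^{-2}$ and $\tau=z^{-12}$, and average over the core. Since $\mathbb E|R|/p=O(m/z^{12})$,
$$\mathbb E|B(b')|\le(1+z^{-2})\big(\eta_{j+1}+O(z^{-10}\log z)\big)m\le(1+z^{-2})(\eta_{j+1}+z^{-9})m .$$
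Adding $\mathbb E|E_{\rm rej}|\le2m/z^9$ gives $\mathbb E|E'|\le\eta_jm$.

**Cost.** For an input with $m$ edges, the graph at depth $j$ has at most $2^{-j}m$ edges in expectation. It is therefore nonempty with probability at most $\min(1,2^{-j}m)$. The expected work is $\sum_j2^{-j}m\,z_j^{O(1)}=z_0^{O(1)}m$. The expected depth is $\sum_j\min(1,2^{-j}m)(z_j\log m)^{O(1)}=(z_0\log m)^{O(1)}$. ∎

## 5. A chain of reweightings

From now on $z$ is a fixed, sufficiently large power of two. Put
$$\kappa=z^{16},\qquad\theta=256z^{-9}.$$
The solver will rely on the fact that $\theta\sqrt\kappa\log\kappa\to0$ as $z\to\infty$. As in [KMP11], one spanning tree is scaled up along the whole chain.

**Proposition 7.** Given a connected weighted multigraph and an integer $J\ge0$, one can compute a random spanning tree $T$, edge weights $\omega_0,\dots,\omega_J$, and numbers $a_e\ge1$ for $e\notin T$, with the following properties. Let $d_j$ be the shortest-path metric for the lengths $1/\omega_j$.

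- **(C1)** $w\le\omega_0$ and $\omega_j\le\omega_{j+1}\le\kappa\omega_j$. On $T$, $\omega_j=\kappa^j\omega_0$.
- **(C2)** $\omega_j(e)\,d_j(u,v)\le\theta^ja_e$ for every $e=uv\notin T$.
- **(C3)** $\mathbb E\,\omega_0(e)\le2w_e$ for every $e$, and $\mathbb E\sum_{e\notin T}a_e\le4m$.

The expected work is $O(m)$ and the expected depth is $(J+1)\log^{O(1)}m$. The weights are stored implicitly, and $\omega_j(e)$ can be evaluated in $O(j+1)$ time.

*Proof.* We use induction on $J$. We also compute a number $D_e$ for every edge and maintain two more invariants:

- **(C4)** $\omega_j(e)\le(\kappa\theta)^ja_e\,\omega_0(e)$ for $e\notin T$.
- **(C5)** $d_j(u,v)\le\theta^jD_e$ and $\mathbb ED_e\le2r_e$ for every $e=uv$.

For $J=0$, take any spanning tree, $\omega_0=w$, $a_e=1$ and $D_e=r_e$. A graph without edges needs no work. Now let $J\ge1$.

**The smaller graph.** Apply Theorem 2. Extend the boosted forest to a spanning tree $T_0$ using edges of boost one, and remove the edges of $T_0$ from $E'$. Let $H=T_0\cup E'$, with weights $w'$ that are boosted on $T_0$ and unchanged on $E'$. Put $r'=1/w'$. Then $w'\ge w$ on $H$, and $\mathbb E[w'_e\mathbf 1_{e\in H}]\le3w_e$.

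Apply Lemma 3 to $T_0$ and the endpoints of $E'$, with unit masses and $s=\kappa/32$, obtaining $W$. Each segment has at most $\kappa/16$ edges. Regard each edge of $E'$ as a segment too.

Let $K$ be the connected graph on $W$ with one edge $k$ per segment, whose resistance $R_k$ is the segment's total $r'$-resistance. Then
$$\mathbb E|E(K)|\le5\,\mathbb E|E'|+128m/\kappa\le21m/z^9. \tag{3}$$
Recurse on $K$ with $J-1$. We mark its outputs with a superscript $K$.

Independently, choose one edge $e_k$ in each segment $k$. Choose it among the edges with $r'_e\ge8R_k/\kappa$, with probability proportional to $r'_e$. These edges carry at least half of $R_k$, so
$$\Pr[e_k=e\mid H,w']\le2r'_e/R_k. \tag{4}$$
Call $e_k$ a *cut edge* if $k\notin T^K$. Deleting the cut edges from $H$ leaves a spanning tree, which is our $T$.

**The weights.** Put $\beta_k=R_k\omega_0^K(k)\ge1$. For $e\in H$, let $\hat w_e=\beta_kw'_e$ if $e$ lies in segment $k$, and let $\hat w_e=w'_e$ if it lies in no segment. Define:

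- for $e\notin H$: $\omega_j(e)=w_e$ for all $j$;
- for $e\in H$: $\omega_0(e)=\max(w_e,\hat w_e/8)$, which lies in $[\hat w_e/8,\ \hat w_e]$;
- for $e\in T$: $\omega_j(e)=\kappa^j\omega_0(e)$;
- for a cut edge: $\omega_{j+1}(e_k)=(\kappa/8)\,\omega_j^K(k)$ and $a_{e_k}=3a_k^K/\theta$.

For a cut edge $e=e_k$,
$$\omega_0(e)\le\frac{\beta_k}{r'_e}\le\frac{\kappa\beta_k}{8R_k}=\omega_1(e)\le\frac{\kappa\beta_k}{8r'_e}\le\kappa\omega_0(e).$$
Together with (C1) for $K$, this proves (C1). By (C4) for $K$,
$$\omega_{j+1}(e)\le(\kappa\theta)^ja_k^K\omega_1(e)\le(\kappa\theta)^{j+1}a_e\omega_0(e),$$
which is (C4) for cut edges. Since $\mathbb E[\beta_k\mid H,w']\le2$, every edge satisfies $\mathbb E\omega_0(e)\le w_e+6w_e/8\le2w_e$.

**Distances.** Under $\omega_{j+1}$, the edges of segment $k$ that belong to $T$ have total resistance at most
$$\frac8{\kappa^{j+1}\omega_0^K(k)}\le\frac8{\kappa\,\omega_j^K(k)} .$$
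Its cut edge, if it has one, has resistance $8/(\kappa\omega_j^K(k))$. Hence $d_{j+1}\le(16/\kappa)d_j^K$ on $W$.

Let $e_k=uv$ be a cut edge whose segment has ends $x,y$. Walking from $u$ and $v$ to these ends gives
$$d_{j+1}(u,v)\le\frac8{\kappa^{j+1}\omega_0^K(k)}+\frac{16}\kappa d_j^K(x,y). \tag{5}$$
Multiply by $\omega_{j+1}(e_k)$ and use (C4) and (C2) for $K$. The result is at most $3\theta^ja_k^K=\theta^{j+1}a_{e_k}$. This proves (C2) for cut edges, the case of index $0$ being trivial.

Next define
$$D'_e=\begin{cases}8r'_e&e\in T,\\ 8R_k+16D_k^K&e=e_k\text{ a cut edge},\\ \sum_fD'_f&e\notin H,\end{cases}$$
where the sum runs over the $T_0$-path between the ends of $e$. By (5) and $1/\kappa\le\theta$, every edge $e=uv$ satisfies $d_{j+1}(u,v)\le\theta^jD'_e/\kappa$. So $D_e=r_e+D'_e/(\kappa\theta)$ satisfies the distance bound in (C5).

For $e\in H$, (4) and (C5) for $K$ give
$$\mathbb E[D'_e\mid H,w']\le8r'_e+\frac{2r'_e}{R_k}(8R_k+32R_k)=88r'_e .$$
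By Theorem 2(4), every edge of $G$ therefore satisfies $\mathbb ED'_e\le88(1+2z^7)r_e\le\kappa\theta r_e$. This completes (C5).

For $e\notin H$, set $a_e=w_eD_e\ge1$. Then (C2) follows from (C5), and (C4) is immediate. By (3),
$$\mathbb E\sum_{e\notin T}a_e\le2m+\frac3\theta\cdot4\cdot\frac{21m}{z^9}\le4m .$$

Each level takes linear expected work and polylogarithmic expected depth, and the expected sizes decrease geometrically by (3). Evaluating $\omega_j(e)$ follows at most $j$ pointers. ∎

## 6. Solving along the chain

We may assume that $G$ is not a tree and that $m$ exceeds a sufficiently large constant. Ground one vertex $o$: delete its row and column from every Laplacian, making them positive definite. Let $\chi_e$ be the signed incidence vector of $e$ with coordinate $o$ deleted.

Fix a chain from Proposition 7 with $J=\lceil7\log_2\log_2m\rceil$. Round each $a_e$ up to a power of two, and put $a=\sum_{e\notin T}a_e$. Let $A_j$ be the Laplacian of $(G,\omega_j)$ and let $X$ be that of $(T,\omega_0)$.

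Effective resistance is at most the resistance of any connecting path. So (C1) and (C2) give
$$A_j\preceq A_{j+1}\preceq\kappa A_j,\qquad\omega_j(e)\,\chi_e^\top A_j^{-1}\chi_e\le\theta^ja_e\quad(e\notin T). \tag{6}$$

**Proposition 8.** Suppose $a\le32m$. Given $g$, in $O(m)$ expected work and polylogarithmic expected depth one can compute $y$ such that, with probability at least $1/2$,
$$\|y-A_0^{-1}g\|_{A_0}\le\tfrac12\|g\|_{A_0^{-1}} .$$

The rest of this section proves the proposition. Define the constants
$$t=3\sqrt\kappa,\qquad\gamma=\frac1{512t^2},\qquad s=\lceil\log_2(1/\gamma)\rceil,\qquad Q=ts .$$
Since $Q=O(z^8\log z)$, taking $z$ large ensures $Q\theta\le1/2$.

For a random vector $x$, write $|x|_A=(\mathbb E\|x\|_A^2)^{1/2}$. This satisfies the triangle inequality.

### 6.1 Sampled products

Draw $N$ edges $e_1,\dots,e_N\notin T$ independently with probabilities $a_e/a$. An array containing $a_e$ copies of each edge makes each draw take constant time. Put
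$$\hat A_j=\kappa^jX+\frac1N\sum_{i=1}^N\frac a{a_{e_i}}\,\omega_j(e_i)\,\chi_{e_i}\chi_{e_i}^\top .$$
Then $\mathbb E\hat A_j=A_j$. For fixed $x$, independence and (6) give
$$\mathbb E\|(\hat A_j-A_j)x\|^2_{A_j^{-1}}\le\frac1N\sum_{e\notin T}\frac a{a_e}\,\omega_j(e)^2(\chi_e^\top x)^2\,\chi_e^\top A_j^{-1}\chi_e\le\frac{a\theta^j}N\|x\|_{A_j}^2 .$$

In the two procedures below, **every occurrence of $\hat A_j$ uses a fresh sample** of size $N=\lceil32m\theta^j/\gamma^2\rceil$. Thus, for any previously computed $x$,
$$|(\hat A_j-A_j)x|_{A_j^{-1}}\le\gamma\,|x|_{A_j}. \tag{7}$$
All samples come from the original graph. The oversampling factor $\gamma^{-2}$ therefore does not compound across levels.

### 6.2 The iteration

We use inexact preconditioned Chebyshev iteration [GO88]. Let $\mathsf T_i$ and $\mathsf U_i$ be the Chebyshev polynomials of the first and second kinds. Put $\lambda=\kappa/(\kappa-1)$ and $c_i=\mathsf T_i(\lambda)$.

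**$\mathrm{Refine}_j(h)$.** Start with $y_0=0$, iterate
$$y_{i+1}=y_i+\mathrm{Solve}_j(h-\hat A_jy_i),$$
and return $y_s$.

**$\mathrm{Solve}_j(g)$, for $j<J$.** Start with $x_0=0$. For $i=0,\dots,t-1$, compute
$$u_i=x_i+\mathrm{Refine}_{j+1}(g-\hat A_jx_i),\qquad x_{i+1}=\begin{cases}u_0&i=0,\\ (2\lambda c_iu_i-c_{i-1}x_{i-1})/c_{i+1}&i\ge1.\end{cases}$$
Return $x_t$.

Each call to $\mathrm{Solve}_j$ makes $Q$ calls to $\mathrm{Solve}_{j+1}$. The bottom procedure $\mathrm{Solve}_J$ is defined in Section 6.3. Call level $j$ *accurate* if, for every fixed $g$,
$$|\mathrm{Solve}_j(g)-A_j^{-1}g|_{A_j}\le\tfrac14\|g\|_{A_j^{-1}} .$$
Calls use fresh randomness, so by conditioning this bound also applies to previously computed random inputs.

**Lemma 9.** If level $j+1$ is accurate, so is level $j$.

*Proof.* Write $A=A_j$ and $B=A_{j+1}$.

First consider $\mathrm{Refine}_{j+1}(h)$. Measure errors in units of $\|h\|_{B^{-1}}$, and let $\epsilon_i=|y_i-B^{-1}h|_B$. By (7), the sampled product has error at most $\gamma(1+\epsilon_i)$. Hence
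$$\epsilon_{i+1}\le\gamma(1+\epsilon_i)+\tfrac14\big(\epsilon_i+\gamma(1+\epsilon_i)\big)\le\tfrac12\epsilon_i+2\gamma .$$
So $\mathrm{Refine}_{j+1}$ has relative error at most $2^{-s}+4\gamma\le5\gamma$.

Now consider $\mathrm{Solve}_j(g)$. Put $x^*=A^{-1}g$, measure errors in units of $\|x^*\|_A$, and redefine $\epsilon_i=|x_i-x^*|_A$. Write
$$u_i=x_i+B^{-1}(g-Ax_i)+\delta_i .$$
If $\epsilon_i\le2$, then $A\preceq B$, (7) and the bound for $\mathrm{Refine}$ give
$$|\delta_i|_A\le|\delta_i|_B\le5\gamma\big(\epsilon_i+\gamma(1+\epsilon_i)\big)+\gamma(1+\epsilon_i)\le16\gamma. \tag{8}$$

The operator $P=\lambda(I-B^{-1}A)$ is self-adjoint in the $A$-inner product and has spectrum in $[0,1]$. Since $c_{i+1}=2\lambda c_i-c_{i-1}$, the vectors $v_i=c_i(x_i-x^*)$ satisfy
$$v_1=Pv_0+\lambda\delta_0,\qquad v_{i+1}=2Pv_i-v_{i-1}+2\lambda c_i\delta_i .$$
Therefore
$$v_k=\mathsf T_k(P)v_0+\lambda\mathsf U_{k-1}(P)\delta_0+\sum_{i=1}^{k-1}2\lambda c_i\mathsf U_{k-1-i}(P)\delta_i .$$
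On $[0,1]$ we have $|\mathsf T_k|\le1$ and $|\mathsf U_k|\le k+1$. Also $\lambda\le2$, and the $c_i$ increase. For $k\le t$ it follows that
$$\epsilon_k\le\frac1{c_k}+4t\sum_{i<k}|\delta_i|_A .$$
Induction using (8) gives $\epsilon_k\le1/c_k+64t^2\gamma=1/c_k+1/8\le2$. Finally, $c_t\ge1+t^2(\lambda-1)\ge9$, so $\epsilon_t\le1/9+1/8<1/4$. ∎

### 6.3 Running calls on compressed trees

As written, every call handles vectors of dimension $n-1$. We now compute the same results in smaller dimension.

The recursion tree and the sampling distributions do not depend on the vectors. We may therefore draw all sampled edges in advance. For a call $\nu$ to $\mathrm{Solve}$, let $n_\nu$ be one plus the number of edges drawn by $\nu$ and its descendants. Root $T$ at $o$, and let $W_\nu$ be the LCA closure of $o$ and the endpoints of those edges. Then $|W_\nu|=O(n_\nu)$, and a child's set is contained in its parent's.

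Let $X_\nu$ be the grounded Laplacian of $(T,\omega_0)$ compressed to $W_\nu$. By the series law, $X_\nu^{-1}$ is the corresponding principal submatrix of $X^{-1}$. We pad vectors on $W_\nu$ with zeros when needed. Put
$$\bar g=X_\nu\big((X^{-1}g)|_{W_\nu}\big).$$
This vector is supported on $W_\nu$, and $X^{-1}\bar g$ agrees with $X^{-1}g$ there. A level-$j$ call will return
$$\xi_jX^{-1}(g-\bar g)+X^{-1}X_\nu\bar y, \tag{9}$$
where $\bar y$ is computed from $\bar g$ on the compressed tree, and the scalar $\xi_j$ depends only on $j$.

**The bottom level.** A call to $\mathrm{Solve}_J$ draws one matrix $\hat A_J=\kappa^JX+\hat Y$, using $N=\lceil c\,m\theta^J\log m\rceil$ edges for a large constant $c$. By (6), each sampled term is at most $(a\theta^J/N)A_J$. The deterministic term can be split into equally small pieces. Fact B gives
$$0.9A_J\preceq\hat A_J\preceq1.1A_J$$
except with probability $m^{-2}$.

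Set $\xi_J=\kappa^{-J}$. With $\bar y=(\kappa^JX_\nu+\hat Y)^{-1}\bar g$, expression (9) equals $\hat A_J^{-1}g$. Indeed, its first term vanishes on $W_\nu$ and is mapped by $\hat A_J$ to $g-\bar g$. Its second term equals $\bar y$ on $W_\nu$ and is mapped to $\bar g$.

The two terms are $\hat A_J$-orthogonal. Also, $\bar y\mapsto X^{-1}X_\nu\bar y$ is an isometry from the norm of $\kappa^JX_\nu+\hat Y$ to that of $\hat A_J$. So (9) does not increase relative error.

We compute $\bar y$ by Fact A with $O(\log m)$ repetitions, and return (9). Except with probability $2m^{-2}$, the result has relative error at most $1/9+1/90<1/4$ in the $A_J$-norm.

**The other levels.** Fix all random choices, and let $\Phi_\nu$ be the map computed by a level-$j$ call $\nu$. We claim that
$$\Phi_\nu(g)=X^{-1}\Big(\xi_jg+\Psi_\nu\big((X^{-1}g)|_{W_\nu}\big)\Big) \tag{10}$$
for a possibly nonlinear map $\Psi_\nu$ whose values are supported on $W_\nu$. At level $J$ this follows from (9).

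For $j<J$, call a vector a *demand* if it has the form $\alpha g+\psi$. Here $\alpha$ must be a scalar independent of $g$ and of the random choices, and $\psi$ must be supported on $W_\nu$ and determined by $(X^{-1}g)|_{W_\nu}$. Call $X^{-1}$ times a demand a *potential*.

Both classes are closed under the linear combinations used in the procedures. Multiplication by $\hat A_j$ or $\hat A_{j+1}$ maps potentials to demands, because the sampled edges read and write only coordinates in $W_\nu$. By induction, a child call maps demands to potentials. The output is therefore a potential, which proves (10).

To find $\xi_j$, run the procedure on scalars, with $X=g=1$, no sampled edges, and each child call replaced by multiplication by $\xi_{j+1}$. This takes constant time per level.

Equation (10) implies
$$\Phi_\nu(g)=\xi_jX^{-1}(g-\bar g)+\Phi_\nu(\bar g).$$
On input $\bar g$, all demands are supported on $W_\nu$. Each potential is then determined by its values on $W_\nu$, and $X$ acts on these values as $X_\nu$. So the call on $\bar g$ can run entirely on the compressed tree, and (9) recovers $\Phi_\nu(g)$.

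A parent evaluates (9) for a child with its own compressed Laplacian in place of $X$. It also builds the child's tree and relabels the child's sampled edges. A call has only constantly many children and products. Thus call $\nu$ costs $O(n_\nu)$ expected work and polylogarithmic expected depth, apart from its children and any use of Fact A.

### 6.4 Total cost and success probability

There are $Q^j$ calls at level $j$, and $Q^J=\log^{O(1)}m$. The total expected depth is therefore polylogarithmic.

Let $S_j$ be the number of edges drawn directly by level-$j$ calls, including those for the products in their $\mathrm{Refine}$ loops. Since $Q\theta\le1/2$,
$$S_j=O(2^{-j}m+Q^j)\quad(j<J),\qquad S_J=O(2^{-J}m\log m+Q^J).$$
An edge drawn at level $j$ contributes to $n_\nu$ for $j+1$ calls, and its weight takes $O(j+1)$ time to evaluate. The total expected work is
$$O\Big(m+\sum_{j=0}^J(j+1)S_j+S_J\log^5m\Big)=O(m)+\log^{O(1)}m=O(m).$$

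For correctness, consider an idealized run in which any bottom-level answer with relative error above $1/4$ is replaced by the exact answer. In that run level $J$ is accurate, so Lemma 9 makes level $0$ accurate. By Markov's inequality, its relative error is at most $1/2$ with probability at least $3/4$.

The real and idealized runs differ with probability at most $2Q^Jm^{-2}\le1/4$. This proves Proposition 8. ∎

## 7. Proof of Theorem 1

**Connected Laplacians.** Let $L$ be a grounded Laplacian, and start with $x=0$. One round does the following.

1. Compute the residual $h=g-Lx$ and a fresh chain. If $a>32m$, end the round.
2. Apply Proposition 8 to $h$, obtaining $y$.
3. Replace $x$ by $x+y$ if this decreases $x^\top Lx-2g^\top x$.

A round never increases the error. Condition on $x$, let $y^*=L^{-1}h$, and measure errors in units of $\|y^*\|_L$.

By (C3), $\mathbb E\|y^*\|_{A_0}^2\le2$, and after rounding $\mathbb Ea\le8m$. With probability at least $1/4$, therefore, both $\|y^*\|_{A_0}^2\le4$ and $a\le32m$. In that case Cauchy–Schwarz gives
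$$\|h\|_{A_0^{-1}}^2\ge\frac{(h^\top y^*)^2}{\|y^*\|_{A_0}^2}\ge\frac14 .$$
If Proposition 8 also succeeds, then $L\preceq A_0$ yields
$$\|y^*-y\|_L^2\le1-2h^\top y+\|y\|_{A_0}^2=1-\|h\|_{A_0^{-1}}^2+\|y-A_0^{-1}h\|_{A_0}^2\le1-\frac3{16}.$$
This happens with probability at least $1/8$.

Abort a round, leaving $x$ unchanged, if its work or depth exceeds $32$ times the corresponding bound on its expectation. This has probability at most $1/16$. Each round now takes $O(m)$ work and polylogarithmic depth in the worst case. It multiplies the expected squared error by at most $1-3/256$. Hence $O(\log(1/\varepsilon))$ rounds suffice.

**General Laplacians.** Subtract from $g$ its mean on each connected component. Choose one vertex from each component and identify these vertices as the ground. The resulting connected system has the same energy norm, and the same solution up to the kernel.

**SDD matrices.** We use Gremban's reduction [Gre96]. Create two vertices $i,i'$ for each index $i$, and add the following edges.

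- For $A_{ij}<0$, add $ij$ and $i'j'$, each of weight $|A_{ij}|$.
- For an off-diagonal $A_{ij}>0$, add $ij'$ and $i'j$, each of weight $A_{ij}$.
- Add $ii'$ with weight $\frac12\big(A_{ii}-\sum_{j\ne i}|A_{ij}|\big)$, if this is positive.

The resulting Laplacian $L$ has $O(m)$ nonzero entries. It commutes with swapping the two copies and satisfies $L(x,-x)=(Ax,-Ax)$. Hence $L^+(g,-g)=(A^+g,-A^+g)$.

From an approximate solution $(x_1,x_2)$, return $(x_1-x_2)/2$. Projection onto antisymmetric vectors does not increase the $L$-seminorm, so the relative error does not increase. Since $m\le n^2$, the depth is polylogarithmic in $n$. This proves Theorem 1. ∎
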